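\documentclass[leqno,twoside,11pt]{amsart}
\usepackage{amssymb,latexsym}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\dvol}{\,\mathrm{dvol}}
\newcommand{\dist}{\mathrm{dist}}

\begin{document}

\title[The energy gap for hyperbolic plates]
{Scaling laws for hyperbolic plates and the energy gap between smooth and
$W^{2,2}$ isometric immersions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{74K20, 53A05, 49J45}
\keywords{non-Euclidean plates, isometric immersions, Lavrentiev phenomenon,
Hilbert's theorem, sine-Gordon equation}

\begin{abstract}
We study the shapes selected by a thin elastic sheet whose target metric has
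constant negative curvature. In the limit of vanishing thickness, such a sheet
minimizes the bending energy among $W^{2,2}$ isometric immersions. It has been
conjectured that on large sheets the smooth immersions cannot approach this
minimum.

We prove the conjecture and find the exponents of both energies. On the hyperbolic
disc of radius $R$ the minimum is of order $e^{R}$, whereas the infimum over
$\mathcal C^2$ immersions is of order $e^{2R}$, up to a factor of $R$. The main
ingredient is an effective version of Hilbert's theorem, with the sharp exponent.
As a corollary, every limit shape of a large sheet is singular in a number of
disjoint regions proportional to its area, and these regions form a cascade of layers.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The edge of a torn plastic sheet or of a ruffled leaf carries waves on top of waves
\cite{SRMSS}, and wavy shapes also appear in gel discs with a programmed metric of
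negative curvature \cite{KES}. In each case the material prescribes the lengths, and
the shape is left to energy minimization. Extending the work of Friesecke, James and
M\"uller \cite{FJM}, Lewicka and Pakzad \cite{LP} showed that a very thin sheet of
this kind minimizes a bending energy over the $W^{2,2}$ isometric immersions of its
metric, provided that one exists.

A basic question is whether the minimizers really use the low regularity which this
space allows. For flat metrics on sufficiently regular domains, smooth isometric
immersions are dense \cite{Pa, Ho}. For positively curved metrics, all $W^{2,2}$
isometric immersions are smooth in the interior \cite{HV}. For negative curvature,
Gemmer, Sharon, Shearman and Venkataramani \cite{GV, GSSV, SV} studied immersions with
\emph{branch points}, at which more than four asymptotic rays meet. They conjectured
that branch points lower the energy of large sheets, and that this is the origin of
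the observed cascades. For hyperbolic discs of radius $R$, the numerical and heuristic
evidence in \cite{SV} points to a maximal curvature of order $e^{cR}$ for smooth
surfaces, against $e^{c\sqrt R}$ for branched ones.

Recently, Derfner, Kupferman and Maor \cite{DKM} proved that an immersion with a
branch point is not a $W^{2,2}$ limit of $\mathcal C^2$ isometric immersions. They
stated the \emph{energy gap conjecture}: on a large negatively curved sheet, the
infimum of the bending energy over $W^{2,2}$ is strictly below the infimum over
$\mathcal C^2$. They list it as open even for constant curvature.

In this paper we prove the conjecture for constant curvature, and we show that the
smooth infimum is essentially the square of the true minimum (Theorem \ref{main}).
We then deduce that minimizers are singular throughout the sheet (Theorem
\ref{singular}), and that the same holds for the limits of $3$d plates (Corollary
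\ref{plates}).

The main difficulty is the lower bound for smooth surfaces. Every hyperbolic disc has
a smooth isometric immersion in $\R^3$, although by Hilbert's theorem \cite{Hi} the
whole plane has none. Hilbert's argument bounds the area of asymptotic rectangles by
means of the formula of Hazzidakis \cite{Haz}. Applied to a disc, it yields a
curvature of order $R^2$ somewhere, which is negligible next to the area $e^R$.
We prove that the curvature near the centre is on average at least $ce^R/\sqrt R$
(Theorem \ref{hilbert}). The key observation is that the area $V(u,v)$ of concentric
asymptotic rectangles satisfies the closed inequality $V_{uv}\geq|\sin V|$, however the
angle between the asymptotic lines oscillates.

The singular competitors come from a variant of the surgery in \cite{GSSV, SV}, where
a branch point is inserted whenever that angle becomes too large. We carry out the
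construction in full, because we need a rigorous bound on its energy.

\section{Overview of the main results}

Let $(\Hy,g)$ be the hyperbolic plane of curvature $-1$, with geodesic balls
$B(x,r)$. Fix $o\in\Hy$ and put $D_R=B(o,R)$, so that the area of $D_R$ is
$|D_R|=2\pi(\cosh R-1)$. By $c, C$ we denote positive constants, which are absolute
unless stated otherwise.

Let $\mathcal A(D_R)$ be the set of $y\in W^{2,2}(D_R,\R^3)$ with
$(\nabla y)^T\nabla y=g$ a.e. For such $y$ we write $\vec n$ for the unit normal and
$\Pi$ for the second fundamental form, and we define the bending energy:
$$E(y)=\int_{D_R}|\Pi|^2\dvol.$$
All norms are taken with respect to $g$. Recall that $|\Pi|$ equals the norm of the
covariant Hessian of $y$, and that the Gauss equation $\det_g\Pi=-1$ holds a.e.\ (see
\cite{DKM}). In particular $|\Pi|^2\geq 2$. We compare the two quantities:
$$m(R)=\inf_{\mathcal A(D_R)}E,\qquad
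m_{reg}(R)=\inf_{\mathcal A(D_R)\cap\,\mathcal C^2(D_R)}E.$$
The first infimum is attained, by the direct method.

\begin{theorem}\label{main}
For every $R\geq1$ there holds:
$$c\,e^{R}\leq m(R)\leq C e^{R}\qquad\mbox{and}\qquad
\frac{c}{R}\,e^{2R}\leq m_{reg}(R)\leq CR\,e^{2R}.$$
In particular, $m(R)<m_{reg}(R)$ for all sufficiently large $R$.
\end{theorem}

The lower bound on $m_{reg}$ is local, and it uses less than $\mathcal C^2$
regularity. Let $y$ be a $W^{2,2}_{loc}$ isometric immersion of a ball $B\subset\Hy$.
By a \emph{net} of $y$ on $B$ we mean a local homeomorphism $\Psi:B\to\R^2$ whose local
inverses $\Phi=\Phi(u,v)$ are locally Lipschitz and satisfy, almost everywhere:
\begin{equation}\label{net}
\Phi^*g=\dd u^2+2\cos\omega\,\dd u\,\dd v+\dd v^2,\qquad
\Phi^*\Pi=\pm2\sin\omega\,\dd u\,\dd v,
\end{equation}
where the angle $\omega$ takes values in $(0,\pi)$ and solves, in the sense of
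distributions:
\begin{equation}\label{sg}
\omega_{uv}=\sin\omega.
\end{equation}
Every $\mathcal C^2$ isometric immersion has a net (Lemma \ref{lemnet}). The definition
also allows $\Pi$ to jump across asymptotic curves. We record that (\ref{net})
implies:
\begin{equation}\label{curv}
\dvol=\sin\omega\,\dd u\,\dd v,\qquad |\Pi|^2=\frac{4}{\sin^2\omega}-2.
\end{equation}

\begin{theorem}\label{hilbert}
Let $\rho\geq6$ and assume that $y$ has a net on $B(x,\rho)$. Then:
$$\int_{B(x,3)}|\Pi|\dvol\geq c\,\frac{e^{\rho}}{\sqrt\rho}.$$
\end{theorem}

The exponent is optimal, since $B(x,\rho)$ has a smooth isometric immersion with
$|\Pi|\leq Ce^\rho$ (see section \ref{secmain}). Consequently, the largest hyperbolic
disc having a $\mathcal C^2$ isometric immersion with principal curvatures bounded by
$\kappa$ has radius $\log\kappa+O(\log\log\kappa)$, as $\kappa\to\infty$.

\medskip

We next describe the configurations of low energy. Given $y\in\mathcal A(D_R)$, call a
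ball $B\subset D_R$ \emph{singular} if both of the following hold:
\begin{itemize}
\item[(a)] $y$ has no net on $B$,
\item[(b)] $y_{\mid B}$ is not a limit in $W^{2,2}_{loc}(B)$ of $\mathcal C^2$
isometric immersions of $B$.
\end{itemize}

\begin{theorem}\label{singular}
Let $y\in\mathcal A(D_R)$.
\begin{itemize}
\item[(i)] For $6\leq\rho<R$, all points of $D_{R-\rho}$ outside a set of area at most
$C\rho e^{-2\rho}E(y)$ are centres of singular balls of radius $\rho$.
\end{itemize}
Assume further that $E(y)\leq\Lambda e^R$. There exist $\rho_0,c_0>0$, depending only
on $\Lambda$, such that for $R\geq\rho_0+1$:
\begin{itemize}
\item[(ii)] $D_R$ contains at least $c_0e^R$ pairwise disjoint singular balls of
radius $\rho_0$.
\item[(iii)] For every $d\in[\rho_0,R-1]$, at least half of the area of the annulus
$D_{R-d}\setminus D_{R-d-1}$ consists of centres of singular balls of radius $2d/3$.
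\end{itemize}
\end{theorem}

By Theorem \ref{main}, this applies to all minimizers of $E$, with an absolute
$\Lambda$. The balls in (iii) lie at distances between $d/3$ and $5d/3+1$ from the
edge. For large $R$, the singularities therefore occupy at least $c\log R$ disjoint
concentric layers.

\medskip

Finally, we return to plates of positive thickness. Identify $D_R$ with a Euclidean
disc $\Omega$ carrying the Poincar\'e metric $g$. Put $\Omega^h=\Omega\times(-h/2,h/2)$
and let $A$ be the $3\times3$ matrix field $\mathrm{diag}(\sqrt g,1)$. For a plate made
of a homogeneous material, the energy of \cite{LP} reads:
$$I^h(w)=\frac1h\int_{\Omega^h}W_0\big((\nabla w)A^{-1}\big)\det A~\dd x
\qquad\forall w\in W^{1,2}(\Omega^h,\R^3).$$
The density $W_0$ is frame invariant, it vanishes on $SO(3)$, it is $\mathcal C^2$ near
$SO(3)$, and $W_0\geq c\,\dist^2(\cdot,SO(3))$. We use the following results from
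\cite[Theorems 2.4 and 2.5]{LP}. If $I^h(w^h)\leq Ch^2$ then, up to translations and
a subsequence, the maps $w^h(x',hx_3)$ converge in $W^{1,2}(\Omega^1)$ to some
$y\in\mathcal A(D_R)$. Moreover, $h^{-2}I^h$ $\Gamma$-converges to:
$$\mathcal F(y)=\frac1{24}\int_{D_R}\mathcal Q_2(\Pi)\dvol.$$
Here $\Pi$ is written in the normalized coordinate frame, and the quadratic form
$\mathcal Q_2$ depends only on $W_0$ and is positive definite on symmetric matrices.

\begin{corollary}\label{plates}
The following holds for all $R\geq1$, with $c,C,h_0$ and $\Lambda$ depending only on
$W_0$.
\begin{itemize}
\item[(i)] $c\,h^2e^R\leq\inf I^h\leq Ch^2e^R$ for all $0<h<h_0$.
\item[(ii)] $\displaystyle\lim_{h\to0}h^{-2}\inf I^h=\min_{\mathcal A(D_R)}\mathcal F
\leq CRe^{-R}\inf_{\mathcal A(D_R)\cap\,\mathcal C^2(D_R)}\mathcal F$.
\item[(iii)] If $I^h(w^h)\leq\inf I^h+o(h^2)$, then every limit $y$ as above satisfies
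$E(y)\leq\Lambda e^R$, and hence the conclusions of Theorem \ref{singular}.
\end{itemize}
\end{corollary}

\begin{remark}
Suppose that $y$ is assembled from finitely many smooth asymptotic rectangles. Their
coordinates then fit together into a net on every ball free of branch points, so each
singular ball contains a branch point. For a general $y\in\mathcal A(D_R)$, we do not
prove that a singular ball contains a point at which the Gauss map has index different
from $-1$, which is the definition of a branch point in \cite{DKM}. We also leave open
the exact power of $R$ in $m_{reg}$, and the case of variable curvature.
\end{remark}

\section{Two lemmas on asymptotic nets}

Let $J$ be the rotation by $\pi/2$ in the tangent planes of $\Hy$. To a symmetric form
$\Pi=g(S\,\cdot,\cdot)$ we associate the trace-free tensor $\tau=JS$, viewed as a
$1$-form with values in $T\Hy$. The Gauss and Codazzi equations become:
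\begin{equation}\label{gc}
\det\tau=-1,\qquad \dd^\nabla\tau=0,
\end{equation}
where $\dd^\nabla$ is the covariant exterior derivative. Thus $\tau$ has eigenvalues
$\pm1$, and its eigenvectors are the asymptotic directions.

The first lemma is classical for smooth maps, and in the $\mathcal C^2$ class it goes
back to Hartman and Wintner \cite{HW}. We include a short proof.

\begin{lemma}\label{lemnet}
Every $\mathcal C^2$ isometric immersion of a ball $B\subset\Hy$ has a net on $B$.
\end{lemma}

\begin{proof}
The tensor $\tau$ is continuous and satisfies (\ref{gc}) in the sense of distributions.
Choose continuous unit fields $X,Y$ on $B$ with $\tau X=X$ and $\tau Y=-Y$, such that
the oriented angle $\omega$ from $X$ to $Y$ lies in $(0,\pi)$. Let $\eta,\zeta$ be the
dual coframe. Both $\mathrm{Id}=X\eta+Y\zeta$ and $\tau=X\eta-Y\zeta$ are
$\dd^\nabla$-closed, and hence so are $X\eta$ and $Y\zeta$.

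A smooth oriented orthonormal frame identifies the tangent planes with $\mathbb C$.
Then $\nabla=\dd+i\Gamma$ with $\dd\Gamma=\mathrm{dvol}$. Write $X=e^{ia}$ and
$Y=e^{ib}$, where $b-a=\omega$. We obtain:
\begin{equation}\label{closed}
\dd(e^{ia}\eta)=-i\Gamma\wedge e^{ia}\eta.
\end{equation}
Near any given point, the real or the imaginary part of $e^{ia}\eta$ is therefore a
continuous, nowhere vanishing $1$-form with a continuous exterior derivative. By
\cite[Chapter V, Theorem 6.1]{Ha}, every such form is a multiple of $\dd r$ in suitable
local $\mathcal C^1$ coordinates $(r,s)$. Hence $\eta=\lambda\,\dd r$ for a continuous
$\lambda\neq0$, and (\ref{closed}) reads:
$$\partial_s(\lambda e^{ia})=-i\Gamma(\partial_s)\,\lambda e^{ia}.$$
It follows that $\partial_s\lambda=0$ and $\partial_sa=-\Gamma(\partial_s)$. In
particular $\eta$ is closed, and the same argument applies to $\zeta$.

Thus $\eta=\dd u$ and $\zeta=\dd v$ for a local $\mathcal C^1$ diffeomorphism
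$\Psi=(u,v):B\to\R^2$. Since $\partial_u=X$ and $\partial_v=Y$, we get (\ref{net}).
Finally, $a_v=-\Gamma(\partial_v)$ and $b_u=-\Gamma(\partial_u)$, so that
$\omega_{uv}=\dd\Gamma(\partial_u,\partial_v)=\sin\omega$.
\end{proof}

We now derive the crucial estimate. Denote $\Diamond_d=\{(u,v);~|u|+|v|<d\}$.

\begin{lemma}\label{lemgrowth}
Let $d\geq2$ and let a measurable $\omega:\Diamond_d\to[0,\pi]$ solve (\ref{sg}) in
the sense of distributions. Then:
$$\int_{(-1,1)^2}\sin\omega~\dd u\,\dd v\leq C\sqrt d\,e^{-d}.$$
\end{lemma}

\begin{proof}
{\bf 1.} For $u,v\geq0$ with $u+v\leq d$, define:
$$s(u,v)=\sum_{\pm,\pm}\sin\omega(\pm u,\pm v),\qquad
V(u,v)=\int_0^u\!\int_0^v s=\int_{(-u,u)\times(-v,v)}\sin\omega.$$
The function $V$ is Lipschitz and nondecreasing in each variable, and we need to bound
$V(1,1)$. On each rectangle centred at the origin, $\omega-\int_0^u\int_0^v\sin\omega$
has vanishing mixed derivative. It is therefore a.e.\ the sum of a function of $u$ and a
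function of $v$. This gives the formula of Hazzidakis:
$$V(u,v)=\omega(u,v)+\omega(-u,-v)-\omega(u,-v)-\omega(-u,v)\qquad\mbox{a.e.}$$
Since $|\sin|$ is even and subadditive, while $\sin\omega\geq0$, we conclude that:
\begin{equation}\label{key}
0\leq V\leq2\pi\qquad\mbox{and}\qquad|\sin V|\leq s\leq4\qquad\mbox{a.e.}
\end{equation}

\medskip

{\bf 2.} Let $1<L\leq d/2$ and assume that $s(u,v)\geq\phi(u)V(u,v)$ a.e.\ in
$[1,L]^2$, for some bounded $\phi\geq0$. Then on this square:
$$V(u,v)\geq V(1,1)+\int_1^u\!\int_1^v\phi(u')V(u',v')~\dd v'\dd u'.$$
Iterate this inequality and put $z=(L-1)\int_1^L\phi$. We obtain:
\begin{equation}\label{bessel}
V(L,L)\geq V(1,1)\sum_{n=0}^\infty\frac{z^n}{(n!)^2}
\geq c\,V(1,1)\,\frac{e^{2\sqrt z}}{(1+z)^{1/4}},
\end{equation}
by the asymptotics of the Bessel function $I_0(2\sqrt z)$, which is the sum of the
series.

\medskip

{\bf 3.} We claim that, for some absolute $\gamma>0$:
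\begin{equation}\label{crude}
V(1,1)\leq Ce^{-\gamma d}.
\end{equation}
Let $L_1>0$ be the largest $t\leq d/2$ with $V(t,t)\leq\pi/2$. Suppose that $L_1<d/2$
and fix $v\in(L_1,d/2)$. The function $V(\cdot,v)$ is $4v$-Lipschitz, and on $[0,L_1]$
it increases from $0$ to at least $\pi/2$. Hence:
$$\int_0^{L_1}|\sin V(u,v)|~\dd u\geq\frac1{4v}\int_0^{L_1}|\sin V|\,V_u~\dd u
\geq\frac1{4v}.$$
Integrating in $v$ and using (\ref{key}), we get
$2\pi\geq V(d/2,d/2)\geq\frac14\log\frac{d}{2L_1}$. Thus, in all cases:
$$L_1\geq e^{-8\pi}d/2.$$
If $L_1\leq1$, then $d$ is bounded and (\ref{crude}) follows from $V\leq2\pi$.
Otherwise, $s\geq\sin V\geq\frac2\pi V$ on $[1,L_1]^2$, and (\ref{crude}) follows from
(\ref{bessel}) with $L=L_1$ and $\phi=2/\pi$.

\medskip

{\bf 4.} We now improve the rate in (\ref{crude}). Let $u+v\leq d-2$. The rectangle
$[-u,u]\times[-v,v]$ is covered by the squares $(i,j)+[-1,1]^2$, with integers
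$|i|\leq u$ and $|j|\leq v$. Apply (\ref{crude}) on each of the domains
$(i,j)+\Diamond_{d-|i|-|j|}\subset\Diamond_d$. Summing the geometric series gives:
$$V(u,v)\leq C_1e^{-\gamma(d-u-v)}.$$
Fix an absolute $\ell_0\geq1$ with $C_1e^{-2\gamma\ell_0}\leq1$, and put
$L=d/2-\ell_0$. We may assume that $L>1+1/(2\gamma)$, as otherwise $d$ is bounded. On
$[0,L]^2$ we have $V(u,v)\leq e^{-\gamma(L-u)}\leq1$, and so:
$$s\geq\sin V\geq(1-V^2)V\geq\phi(u)V,\qquad\mbox{where }
\phi(u)=1-e^{-2\gamma(L-u)}.$$
For this $\phi$ there holds $L-1-1/(2\gamma)\leq\sqrt z\leq L$. By (\ref{bessel}):
$$1\geq V(L,L)\geq c\,V(1,1)\frac{e^{2L}}{\sqrt L}\geq c\,V(1,1)\frac{e^{d}}{\sqrt d},$$
which proves the lemma.
\end{proof}

\section{An effective Hilbert theorem - a proof of Theorem \ref{hilbert}}

{\bf 1.} Let $\Psi$ be a net on $B=B(x,\rho)$. We regard $\omega$ as a Borel function
on $B$, and we let $\mu$ be the measure on $B$ given by $\dd u\,\dd v$ in each chart.
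By (\ref{curv}):
\begin{equation}\label{mu}
\mathrm{dvol}=\sin\omega~\dd\mu\qquad\mbox{and}\qquad\dd\mu\leq|\Pi|\dvol.
\end{equation}
Write $|z|_1=|u|+|v|$ for $z=(u,v)$. Since $|\Phi_u|=|\Phi_v|=1$ a.e., the local
inverses of $\Psi$ are locally $1$-Lipschitz with respect to this norm.

Let $p\in B$ and $|z|_1<\dist(p,\partial B)$. Consider the segment
$[0,1]\ni t\mapsto\Psi(p)+tz$, and lift it through $\Psi$ starting from $p$. Every
partial lift has length at most $|z|_1$. It therefore converges at its endpoint to a
point of $B$, and it can be continued. Hence the whole segment has a unique lift, whose
endpoint we call $T_zp$. Lifts through a local homeomorphism depend continuously on
the data, so $T_zp$ is continuous in $(z,p)$. Moreover:
$$\Psi(T_zp)=\Psi(p)+z,\qquad\dist(T_zp,p)\leq|z|_1.$$

\medskip

{\bf 2.} For $p\in B(x,3)$, the map $z\mapsto T_zp$ is defined on $\Diamond_{\rho-3}$.
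Up to a shift of $z$, it is locally an inverse of $\Psi$. Thus $z\mapsto\omega(T_zp)$
solves (\ref{sg}), and Lemma \ref{lemgrowth} yields:
\begin{equation}\label{small}
\int_{(-1,1)^2}\sin\omega(T_zp)~\dd z\leq C\sqrt\rho\,e^{-\rho}
\qquad\forall p\in B(x,3).
\end{equation}

\medskip

{\bf 3.} Now fix $z\in(-1,1)^2$. The map $T_{-z}$ sends $B(x,1)$ into $B(x,3)$, and
$T_zT_{-z}p=p$ by the uniqueness of lifts. Hence $T_{-z}$ is injective on $B(x,1)$. It
is a translation in the charts, so it preserves $\mu$. By (\ref{mu}):
$$\int_{B(x,3)}\sin\omega(T_zp)~\dd\mu(p)\geq\int_{B(x,1)}\sin\omega~\dd\mu=|B(x,1)|.$$
We integrate in $z$, and apply Fubini's theorem, (\ref{small}) and (\ref{mu}):
$$4|B(x,1)|\leq C\sqrt\rho\,e^{-\rho}\mu\big(B(x,3)\big)
\leq C\sqrt\rho\,e^{-\rho}\int_{B(x,3)}|\Pi|\dvol.$$
This completes the proof. \qed

\section{The singular competitors}

The purpose of this section is to prove:

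\begin{lemma}\label{lemupper}
For every $R$ there exists $y\in\mathcal A(D_R)\cap W^{2,\infty}(D_R,\R^3)$ with
$|\Pi|\leq C$ a.e., where $C$ does not depend on $R$.
\end{lemma}

The building block is the standard solution of the Goursat problem for (\ref{sg}).

\begin{lemma}\label{lemgoursat}
Let $\gamma:[0,\ell]\to\Hy$ be a continuous, piecewise smooth curve of unit speed. Let
$Y$ be a parallel unit field along $\gamma$, pointing to one side of it at the angle
$\omega_0(u)\in(0,\pi)$ from $\gamma'$. Then there is a continuous map
$\Phi:[0,\ell]\times[0,\infty)\to\Hy$, smooth on the closed strip above each interval
of smoothness of $\gamma$, with the following properties:
\begin{itemize}
\item[(i)] $\Phi(\cdot,0)=\gamma$, $\Phi_v(\cdot,0)=Y$, and $\Phi(0,\cdot)$ is a
geodesic.
\item[(ii)] $|\Phi_u|=|\Phi_v|=1$. The field $\Phi_v$ is continuous and parallel along
the $u$-curves, and $\Phi_u$ is parallel along the $v$-curves.
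\item[(iii)] The angle $\omega$ from $\Phi_u$ to $\Phi_v$ satisfies
$\omega(u,v)=\omega_0(u)+\int_0^u\int_0^v\sin\omega$.
\end{itemize}
\end{lemma}

\begin{proof}
The equation in (iii) has a unique solution, by Picard iteration. This solution is
piecewise smooth and $\omega_v$ is continuous. The forms:
$$\theta^1=\cos\omega\,\dd u+\dd v,\qquad\theta^2=-\sin\omega\,\dd u,\qquad
\varpi=\omega_v\,\dd v$$
satisfy the structure equations of $\Hy$, namely $\dd\theta^1=\varpi\wedge\theta^2$,
$\dd\theta^2=-\varpi\wedge\theta^1$ and $\dd\varpi=\theta^1\wedge\theta^2$. Their
$\dd v$-components are continuous. We may thus integrate them, strip after strip, to a
continuous map $\Phi$ and a continuous orthonormal frame $(e_1,e_2)$ with
$\dd\Phi=\theta^1e_1+\theta^2e_2$ and $\nabla e_1=\varpi e_2$. Then $\Phi_v=e_1$ and
$\Phi_u=\cos\omega\,e_1-\sin\omega\,e_2$, which gives (ii) and (iii). On $\{u=0\}$ we
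have $\omega_v=0$. On $\{v=0\}$, the pair $(\Phi,e_1)$ solves the same differential
equation as $(\gamma,Y)$. The appropriate choice of the initial frame yields (i).
\end{proof}

\medskip

\noindent{\bf Proof of Lemma \ref{lemupper}.}
Fix $\beta=\pi/8$ and $T=6R+1$.

\medskip

{\bf 1.} Let $\gamma$, $Y$ be as in Lemma \ref{lemgoursat}, with:
\begin{equation}\label{data}
\omega_0=\beta+f,\qquad0\leq f\leq2\beta.
\end{equation}
We shall define a map $\Phi$ on the square $[0,\ell]^2$, cut along finitely many
vertical slits, with $\beta\leq\omega\leq7\beta$. We call the slit square a
\emph{sector}, and we build it in \emph{stages}.

A stage starts from a segment $[u_0,u_1]\times\{v_0\}$, on which we are given a curve
and a parallel unit field at the angle $\beta+f(u)+a(u,v_0)$. Here $a(\cdot,v_0)$ is
continuous and nondecreasing, with $a(u_0,v_0)=0$ and $a(u_1,v_0)\leq2\beta$. The first
stage starts from $[0,\ell]\times\{0\}$, with $\gamma$, $Y$ and $a=0$. Lemma
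\ref{lemgoursat} extends the data to $v\geq v_0$, with:
$$\omega=\beta+f(u)+a(u,v),\qquad
a(u,v)=a(u,v_0)+\int_{u_0}^u\!\int_{v_0}^v\sin\omega.$$
As long as $\omega\in(0,\pi)$, the function $a$ is nondecreasing in both variables. By
continuity, we therefore have $0\leq a\leq4\beta$ and $\beta\leq\omega\leq7\beta$ up to
the first height $v_*$ at which $a(u_1,v_*)=4\beta$.

If there is no such $v_*<\ell$, the stage fills $[u_0,u_1]\times[v_0,\ell]$. Otherwise
it fills $[u_0,u_1]\times[v_0,v_*]$, and we choose $u_*\in(u_0,u_1)$ with
$a(u_*,v_*)=2\beta$. We cut the square along $\{u_*\}\times[v_*,\ell]$, and we start
two new stages from the curve $\Phi(\cdot,v_*)$:
\begin{itemize}
\item[--] on $[u_0,u_*]$ we keep the field $\Phi_v$ and the function $a$,
\item[--] on $[u_*,u_1]$ we rotate $\Phi_v$ by $2\beta$ towards $\Phi_u$, and we
replace $a$ by $a-2\beta$.
\end{itemize}
Both sets of data are admissible. A stage which ends with a cut satisfies
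$\int\sin\omega\geq2\beta$, so its rectangle has Euclidean area at least $2\beta$.
Hence the process terminates.

\medskip

{\bf 2.} Let $P=(u_*,v_*)$ be the tip of a slit. Denote by $\sigma$ and $\sigma_1$ the
images of its left and right banks. We observe the following.
\begin{itemize}
\item[(a)] The image of the left side $\{u=0\}$ of the sector is the geodesic in the
direction $Y(0)$. Likewise, $\sigma_1$ is a geodesic. Indeed, a cut does not change
$\Phi_v$ at the left end of a stage.
\item[(b)] Along $\sigma$, the one-sided field $\Phi_u$ is continuous and parallel. The
angle from $\Phi_u$ to $\sigma'$ equals $a$ plus a constant. On this bank $a$ starts
from $2\beta$, increases, and is reset to $2\beta$ whenever it reaches $4\beta$.
\item[(c)] $u_*+v_*>1$. Indeed, $a$ vanishes on the left side of each stage, and
$a_u(u,v)=\int_0^v\sin\omega(u,v')\,\dd v'\leq v$. Thus $2\beta\leq u_*v_*$, and
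$u_*+v_*\geq2\sqrt{2\beta}>1$.
\end{itemize}
At $\Phi(P)$, the curves $\sigma$ and $\sigma_1$ enclose an empty wedge of angle
$2\beta$. Let $Z$ be its unit bisector, and transport $Z$ in parallel along both
curves. Along $\sigma_1$ it makes the constant angle $\beta$ with the tangent. Along
$\sigma$ it makes, by (b), the angle $\beta+(a-2\beta)\in[\beta,3\beta]$. Both sets of
data satisfy (\ref{data}), so they generate two new sectors. By (a), the left sides of
these sectors are mapped to the same geodesic, issuing in the direction $Z$.

\medskip

{\bf 3.} We now glue sectors into a surface. Each sector will have a starting time
$t_0<T$, the side length $\ell=T-t_0$, and the time function $t=t_0+u+v$.

Draw from $o$ sixteen geodesic rays of length $T$, at consecutive angles $\beta$. Each
even ray, with the direction of either neighbouring ray as $Y(0)$, generates a sector
with $t_0=0$ and $f=0$. These sixteen sectors form generation $0$, and we glue them
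along the rays.

Given a tip $P$ in a sector of generation $n$, with $t(P)<T$, we construct the two
sectors of step 2 with $t_0=t(P)$. To this end we use the initial parts of $\sigma$
and $\sigma_1$ of length $T-t(P)\leq\ell-v_*$. We glue the new sectors to the banks,
and to each other along their left sides, and we assign them to generation $n+1$. By
(c), there are only finitely many sectors.

The glued space is compact, and $\Phi$ and $t$ are continuous on it. All unglued edges
lie in $\{t\geq T\}$. Put $\Sigma=\{t<T\}$. Each point of $\Sigma$ is surrounded by a
cycle of coordinate quadrants. On each closed quadrant $\Phi$ is a smooth immersion,
with the corner angle in $[\beta,7\beta]$, and adjacent quadrants are mapped to
opposite sides of their common edge. The sum of the corner angles is therefore a
positive multiple of $2\pi$. At the centre, this sum is $16\beta$. At a tip there are
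six angles, two of which equal $\beta$. At any other point there are four angles. In
all cases the sum is less than $4\pi$, so it equals $2\pi$.

Consequently, $\Phi:\Sigma\to\Hy$ is a local homeomorphism, and it makes $\Sigma$ a
hyperbolic surface. On each smooth piece there holds
$|\nabla t|=1/\cos(\omega/2)<6$. Hence the geodesics of length at most $R$ issuing
from the centre remain in the compact set $\{t\leq6R\}\subset\Sigma$. The exponential
map thus defines a local isometry from $D_R$ into $\Sigma$.

\medskip

{\bf 4.} On each sector of generation $n$, define:
$$\tau=(-1)^n\big(\Phi_u\,\dd u-\Phi_v\,\dd v\big).$$
This tensor is trace-free, with $\det\tau=-1$, and $|\tau|\leq C$ because
$\sin\omega\geq\sin\beta$. On each smooth piece we have $\dd^\nabla\tau=0$, by Lemma
\ref{lemgoursat} (ii).

The tangent of every edge between two pieces is an eigenvector of $\tau$, with the same
eigenvalue on both sides. This is clear inside a sector, and on an edge shared by two
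sectors of the same generation. A bank is a $v$-curve in generation $n$ and a $u$-curve
in generation $n+1$, and there the factor $(-1)^n$ makes the eigenvalues agree.
Integrating by parts on each piece, we conclude that (\ref{gc}) holds on $\Sigma$ in the
sense of distributions.

Pulling back to $D_R$, we obtain a symmetric form $\Pi=-g(J\tau\,\cdot,\cdot)$ with
$|\Pi|\leq C$, which solves the Gauss and Codazzi equations in the sense of
distributions. By \cite{Ma}, on a simply connected domain with a
$W^{1,\infty}_{loc}$ metric, every $L^\infty_{loc}$ solution of these equations is the
second fundamental form of a $W^{2,\infty}_{loc}$ isometric immersion $y$ into $\R^3$.
The covariant Hessian of $y$ is bounded, so $y\in W^{2,\infty}(D_R,\R^3)$. \qed

\section{The two scaling laws - a proof of Theorem \ref{main}}\label{secmain}

Since $|\Pi|^2\geq2$, Lemma \ref{lemupper} gives $2|D_R|\leq m(R)\leq C|D_R|$. This is
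the first assertion.

Let $y\in\mathcal A(D_R)\cap\mathcal C^2(D_R)$. For $R\geq6$, Lemma \ref{lemnet},
Theorem \ref{hilbert} and the Cauchy--Schwarz inequality yield:
$$E(y)\geq\frac1{|D_3|}\Big(\int_{D_3}|\Pi|\dvol\Big)^2\geq\frac cR\,e^{2R}.$$
For $1\leq R<6$, the same bound follows from $E(y)\geq2|D_1|$.

For the upper bound on $m_{reg}$ we use a classical surface of revolution. In Fermi
coordinates around a geodesic through $o$, we have $g=\dd t^2+\cosh^2t~\dd s^2$ and
$D_R\subset\{|t|<R,~|s|<R\}$. Put $\epsilon=e^{-R}$ and define:
$$y(t,s)=\Big(\epsilon\cosh t\cos\frac s\epsilon,~\epsilon\cosh t\sin\frac s\epsilon,~
\int_0^t\sqrt{1-\epsilon^2\sinh^2r}~\dd r\Big).$$
This is a smooth isometric immersion of the closed strip $\{|t|\leq R\}$. Its principal
curvatures are $k$ and $-1/k$, where:
$$1\leq k=\frac{\sqrt{1-\epsilon^2\sinh^2t}}{\epsilon\cosh t}\leq2e^{R-|t|}.$$
Hence $|\Pi|\leq Ce^{R-|t|}$, and:
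$$E(y)\leq CR\int_{-R}^Re^{2(R-|t|)}\cosh t~\dd t\leq CR\,e^{2R}.$$
The proof of Theorem \ref{main} is complete. \qed

\section{The singularities of minimizers - proofs of Theorem \ref{singular} and
Corollary \ref{plates}}

\noindent{\bf Proof of Theorem \ref{singular}.}
{\bf 1.} Let $x\in D_{R-\rho}$ and assume that $B(x,\rho)$ is not singular. Then:
\begin{equation}\label{regball}
\int_{B(x,3)}|\Pi|^2\dvol\geq\frac c\rho\,e^{2\rho}.
\end{equation}
If $y$ has a net on $B(x,\rho)$, this follows from Theorem \ref{hilbert}. Otherwise $y$
is a $W^{2,2}_{loc}$ limit of $\mathcal C^2$ isometric immersions of this ball. Each
of them satisfies (\ref{regball}) by Lemma \ref{lemnet}, and the integral is
continuous under this convergence.

By Fubini's theorem, the integral of the left hand side of (\ref{regball}) over
$x\in D_{R-\rho}$ is at most $|D_3|E(y)$. Hence the set where (\ref{regball}) holds has
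area at most $C\rho e^{-2\rho}E(y)$. This proves (i).

\medskip

{\bf 2.} Let $E(y)\leq\Lambda e^R$ and $R\geq\rho_0+1$, with $\rho_0\geq9$ to be chosen.
Since $|D_{R-\rho_0}|\geq ce^{R-\rho_0}$, the exceptional set in (i) for $\rho=\rho_0$
fills at most the fraction $C\Lambda\rho_0e^{-\rho_0}$ of $D_{R-\rho_0}$. For large
$\rho_0$ this fraction is less than $1/2$. A maximal $2\rho_0$-separated subset of the
remaining set has at least $ce^{R-\rho_0}/|D_{2\rho_0}|$ elements, which proves (ii).

The annulus in (iii) has area at least $ce^{R-d}$. For $\rho=2d/3$, the exceptional set
in (i) has area at most $C\Lambda d\,e^{R-4d/3}$. The ratio of the two areas is at most
$C\Lambda d\,e^{-d/3}$, which is less than $1/2$ for all $d\geq\rho_0$, provided that
$\rho_0$ is large. \qed

\medskip

\noindent{\bf Proof of Corollary \ref{plates}.}
In this proof the constants depend on $W_0$.

Take $y$ from Lemma \ref{lemupper} and put $w(x',x_3)=y(x')+x_3\vec n(x')$. This map is
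Lipschitz. Since $[\nabla y,\vec n]A^{-1}\in SO(3)$, we have:
$$\dist\big((\nabla w)A^{-1},SO(3)\big)\leq|x_3|\,|\Pi|\leq Ch.$$
Near $SO(3)$ there holds $W_0\leq C\,\dist^2(\cdot,SO(3))$. Hence
$I^h(w)\leq Ch^2|D_R|$ for all $h<h_0$, with $h_0$ independent of $R$.

For the lower bound we may replace $W_0$ by $\dist^2(\cdot,SO(3))$, and then $I^h$ is
invariant under the orientation preserving isometries of $\Hy$. By \cite[Theorem 2.6
(iii)]{LP}, a plate whose metric is not flat has energy at least $ch^2$ for small $h$.
We apply this to a unit ball. Since $D_R$ contains at least $ce^R$ disjoint unit balls,
(i) follows.

The compactness and $\Gamma$-convergence recalled in section 2 imply that
$h^{-2}\inf I^h$ converges to $\min\mathcal F$. They also imply that every limit $y$ in
(iii) minimizes $\mathcal F$. Finally, $cE\leq\mathcal F\leq CE$ on $\mathcal A(D_R)$,
so (ii) and (iii) follow from Theorem \ref{main}. \qed

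\begin{thebibliography}{99}

\bibitem{DKM} G. Derfner, R. Kupferman and C. Maor, \emph{Branch points and
non-density for finite-bending isometric immersions of hyperbolic surfaces},
arXiv:2608.10550 (2026).

\bibitem{FJM} G. Friesecke, R. James and S. M\"uller, \emph{A theorem on geometric
rigidity and the derivation of nonlinear plate theory from three-dimensional
elasticity}, Comm. Pure Appl. Math. {\bf 55} (2002), 1461--1506.

\bibitem{GSSV} J. Gemmer, E. Sharon, T. Shearman and S. Venkataramani,
\emph{Isometric immersions, energy minimization and self-similar buckling in
non-Euclidean elastic sheets}, Europhys. Lett. {\bf 114} (2016), 24003.

\bibitem{GV} J. Gemmer and S. Venkataramani, \emph{Shape selection in non-Euclidean
plates}, Physica D {\bf 240} (2011), 1536--1552.

\bibitem{Ha} P. Hartman, \emph{Ordinary differential equations}, Wiley, New York, 1964.

\bibitem{HW} P. Hartman and A. Wintner, \emph{On the asymptotic curves of a surface},
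Amer. J. Math. {\bf 73} (1951), 149--172.

\bibitem{Haz} J. Hazzidakis, \emph{Ueber einige Eigenschaften der Fl\"achen mit
constantem Kr\"ummungsmaass}, J. Reine Angew. Math. {\bf 88} (1880), 68--73.

\bibitem{Hi} D. Hilbert, \emph{Ueber Fl\"achen von constanter Gaussscher Kr\"ummung},
Trans. Amer. Math. Soc. {\bf 2} (1901), 87--99.

\bibitem{Ho} P. Hornung, \emph{Approximation of flat $W^{2,2}$ isometric immersions by
smooth ones}, Arch. Ration. Mech. Anal. {\bf 199} (2011), 1015--1067.

\bibitem{HV} P. Hornung and I. Vel\v ci\'c, \emph{Regularity of intrinsically convex
$W^{2,2}$ surfaces and a derivation of a homogenized bending theory of convex shells},
J. Math. Pures Appl. {\bf 115} (2018), 1--23.

\bibitem{KES} Y. Klein, E. Efrati and E. Sharon, \emph{Shaping of elastic sheets by
prescription of non-Euclidean metrics}, Science {\bf 315} (2007), 1116--1120.

\bibitem{LP} M. Lewicka and R. Pakzad, \emph{Scaling laws for non-Euclidean plates and
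the $W^{2,2}$ isometric immersions of Riemannian metrics}, ESAIM Control Optim. Calc.
Var. {\bf 17} (2011), 1158--1173. Theorem numbers refer to arXiv:0907.1857.

\bibitem{Ma} S. Mardare, \emph{The fundamental theorem of surface theory for surfaces
with little regularity}, J. Elasticity {\bf 73} (2003), 251--290.

\bibitem{Pa} R. Pakzad, \emph{On the Sobolev space of isometric immersions},
J. Differential Geom. {\bf 66} (2004), 47--69.

\bibitem{SRMSS} E. Sharon, B. Roman, M. Marder, G.-S. Shin and H. Swinney,
\emph{Buckling cascades in free sheets}, Nature {\bf 419} (2002), 579.

\bibitem{SV} T. Shearman and S. Venkataramani, \emph{Distributed branch points and the
shape of elastic surfaces with constant negative curvature}, J. Nonlinear Sci.
{\bf 31} (2021), article 13.

\end{thebibliography}

\end{document}
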